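\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\M}{\mathcal M}
\newcommand{\B}{\mathcal B}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\s}{\mathfrak s}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\PGL}{\mathrm{PGL}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\coker}{coker}

\title{Hyperholomorphic Subvarieties of Hitchin Systems\\ and Orbifold Covers}
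\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple complex group and $X$ any closed Riemann surface of genus at least two. We classify the conic hyperholomorphic subvarieties of the moduli space of $G$-Higgs bundles that meet the Hitchin section and whose dimension exceeds an explicit constant depending only on $G$. Each of them comes from an orbifold quotient of $X$ and a subgroup containing the principal $\PGL(2,\CC)$, possibly twisted by diagram automorphisms. No assumption is made on the spectral curves, which may be singular or non-reduced. In every dimension, we show that such a subvariety lies over a linear subspace of the Hitchin base. The results apply to the mirrors of visible Lagrangians proposed by Horn and Schwab.
\end{abstract}

\section{Introduction}

The moduli space $\M_G$ of $G$-Higgs bundles on a closed Riemann surface $X$ is hyperk\"ahler, and the Hitchin map $\Hit\colon\M_G\to\B$ makes it an integrable system. By work of Hausel and Thaddeus~\cite{HT} and of Donagi and Pantev~\cite{DP}, Langlands dual groups give dual integrable systems. Kapustin and Witten~\cite{KW} predicted that this duality takes branes on complex Lagrangians to $(B,B,B)$-branes, which are supported on hyperholomorphic subvarieties. One would therefore like to know what the hyperholomorphic subvarieties of $\M_G$ are.

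Two sources are known for every group. One is Lie theory: a subgroup $H\subset G$ gives a map $\M_H\to\M_G$. The other is the symmetry of the surface, which can be combined with automorphisms of the group \cite{BBG,GR,HeS}. Horn and Schwab~\cite{HS} approached the question from the mirror side. To a visible Lagrangian with a section they attached a subintegrable system, its proposed mirror. For the Lagrangians defined by uniform pillowcase covers and the Hitchin section, they proved that this mirror is hyperholomorphic.

We prove that, beyond a dimension independent of $X$, the two known sources account for all conic hyperholomorphic subvarieties meeting the Hitchin section. Throughout, $G$ is simple of adjoint type and $X=\HH/\Gamma$ has genus $g\geq2$. Consider triples $(\Delta,\h,\chi)$, where
\begin{itemize}\itemsep=0pt
\item $\Delta\supset\Gamma$ is a Fuchsian group,
\item $\h\subset\g$ is a simple subalgebra containing the principal $\slt$,
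\item $\chi\colon\Delta\to\mathrm{Out}(\h)$ is a homomorphism that is trivial on $\Gamma$.
\end{itemize}
Restricting to $\Gamma$ the representations $\Delta\to\mathrm{Aut}(\h)$ that lift $\chi$ and deform the Fuchsian one defines a hyperholomorphic subvariety $Z(\Delta,\h,\chi)\subset\M_G$, see Section~\ref{sec:examples}.

\begin{theo}[Theorem~\ref{theo:class}]\label{theo:main}
Let $Z\subset\M_G$ be a conic hyperholomorphic subvariety that meets the Hitchin section. If
\[ \dim_\CC Z>6\dim G+8\rk G, \]
then $Z=Z(\Delta,\h,\chi)$ for some triple $(\Delta,\h,\chi)$.
\end{theo}

For comparison, $\dim\M_G=(2g-2)\dim G$. The subvariety $Z$ is allowed to lie entirely over the discriminant, as the examples with $\h\neq\g$ typically do. The proof begins with a statement that holds in every dimension. We use the linear structure on $\B$ given by the Kostant slice.

\begin{theo}[Propositions~\ref{prop:linear} and~\ref{prop:periods}]\label{theo:linear}
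Let $Z\subset\M_G$ be a conic hyperholomorphic subvariety that meets the Hitchin section. Then $\Hit(Z)$ is a graded linear subspace of $\B$ of dimension $\frac12\dim Z$, and $Z$ contains the Hitchin section over it.
\end{theo}

The mirror of a conic visible Lagrangian over $\B'$, formed with the Hitchin section, is conic of dimension $2\dim\B'$ and meets that section. So the two theorems give the following converse to the result of Horn and Schwab.

\begin{coro}
Let $\mathcal L\to\B'$ be an irreducible conic visible Lagrangian in $\M_{\mathrm{SL}(n,\CC)}$ with connected fibers, which meets the regular locus and contains the Hitchin section over~$\B'$. Let $\mathcal I\subset\M_{\PGL(n,\CC)}$ be its mirror in the sense of {\rm\cite[Theorem~1.1]{HS}}. If $\mathcal I$ is hyperholomorphic, then $\B'$ is linear. If $\dim\B'>(n-1)(3n+7)$, then $\mathcal I$ is hyperholomorphic if and only if it is one of the $Z(\Delta,\h,\chi)$.
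\end{coro}

The model for Theorem~\ref{theo:main} is Simpson's description of the special subvarieties in rank one~\cite{Si93}. Hitchin~\cite{HiCrit} asked whether certain subintegrable systems in rank two are hyperk\"ahler and showed that one of them is not. The closest classification results concern totally geodesic submanifolds of Teichm\"uller space and are due to Jia~\cite{Jia} and to Apisa and Jia~\cite{AJ}. In Section~\ref{sec:uniform} we borrow from~\cite{Jia} the map defined by a linear system of quadratic differentials, the bound on its degree and a Fourier argument. Lam~\cite{Lam} conjectures that two exceptional totally geodesic surfaces give exotic four-dimensional subvarieties of parabolic Higgs moduli spaces. This suggests that some bound on the dimension is needed. We have not optimized ours, and we do not treat subvarieties disjoint from the Hitchin section.

Section~\ref{sec:prelim} contains preliminaries and the examples. In Section~\ref{sec:base} we prove Theorem~\ref{theo:linear} and show that the base of a large subvariety contains many quadratic differentials. In Section~\ref{sec:uniform} these produce the group $\Delta$. In Section~\ref{sec:class} we find $\h$ and $\chi$ by studying $Z$ at Higgs fields that vanish on a fiber of $X\to\HH/\Delta$.

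\section{Hitchin systems}\label{sec:prelim}

\subsection{Hyperholomorphic subvarieties}

We write $I$ for the complex structure of the Higgs moduli space, $J$ for that of the character variety, and $\Omega$ for the $I$-holomorphic symplectic form. The stable Higgs bundles without automorphisms form a hyperk\"ahler manifold. Its tangent vectors are harmonic pairs $(\dot A,\dot\Phi)$ of a $(0,1)$-form and a $(1,0)$-form. They carry the $L^2$-metric, and $J(\dot A,\dot\Phi)=(i\dot\Phi^*,-i\dot A^*)$. The group $\CC^\times$ scales the Higgs field, and $\Omega$ has weight one.

\begin{defi}
A \emph{hyperholomorphic subvariety} is an irreducible closed algebraic subvariety of the Higgs moduli space that is also complex analytic for $J$. It is \emph{conic} if it is $\CC^\times$-invariant.
\end{defi}

Enlarging the structure group and forming direct sums are finite maps for both $I$ and $J$. The irreducible components of an analytic set are the closures of the connected components of its locus of topological manifold points, so they do not depend on the complex structure. Hence images of hyperholomorphic subvarieties under these maps, and components of their preimages, are hyperholomorphic.

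\begin{lemm}[Verbitsky~\cite{Ve}]\label{lemm:branch}
A closed subset of a hyperk\"ahler manifold that is analytic for $I$ and $J$ is locally a finite union of hyperk\"ahler submanifolds.
\end{lemm}

A hyperk\"ahler submanifold is totally geodesic, so its germ is determined by its tangent space. Its normal bundle is the $\Omega$-complement of its tangent bundle. The orthogonal projection onto its tangent bundle is therefore holomorphic.

\subsection{The Hitchin section}

We recall some facts from \cite{Hi92,Ko}. Fix a principal triple $e_-,e_0,e_+$ spanning $\slt\subset\g$. The corresponding $\PGL(2,\CC)\subset G$ has trivial centralizer, and all non-zero elements of $\slt$ are regular in $\g$. Write
\[ \s=\ker\ad e_+=\bigoplus_{j\geq2}\s_j, \]
where $\ad e_0=2j-2$ on $\s_j$. Then $\s_2=\CC e_+$ and $\sum(2j-1)\dim\s_j=\dim G$. There is a unique invariant polynomial map $\kappa\colon\g\to\s$ with $\kappa(e_-+a)=a$ for $a\in\s$. Its component $\kappa_j$ is homogeneous of degree $j$. For regular $x$, the derivative $d\kappa(x)$ is surjective with kernel $[x,\g]$. We put
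\[ \B=\bigoplus_j\B_j,\qquad \B_j=H^0(X,K^j)\otimes\s_j,\qquad \Hit(P,\Phi)=\kappa(\Phi). \]

The Hitchin section is $s(a)=(P_0,\Phi_a)$ with a fixed bundle $P_0$ and $\Phi_a=e_-+a$. It is $\CC^\times$-equivariant and lies in the smooth locus. The point $o=s(0)$ is the uniformizing representation. Its harmonic metric $h_0$ is induced by the hyperbolic metric, and $\Phi_0^*$ is a multiple of $e_+$. Hence
\begin{equation}\label{eq:commute}
[a,\Phi_0^*]=0\qquad\text{for all }a\in\B.
\end{equation}
A closed conic set meets the Hitchin section exactly when it contains $o$.

There is an involution $\sigma$ of $\g$ acting by $-1$ on $\CC e_-\oplus\s$. The map $(P,\Phi)\mapsto(\sigma P,-\sigma\Phi)$ is a holomorphic isometry that fixes $s(\B)$, preserves $\Hit$ and reverses $\Omega$. Comparing its eigenspaces shows that $s(\B)$ is Lagrangian and that along it
\begin{equation}\label{eq:vertical}
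\ker d\Hit=ds(\B)^\perp=J\,ds(\B).
\end{equation}

\subsection{Examples from subgroups and orbifolds}\label{sec:examples}

By Dynkin~\cite{Dy}, the simple subalgebras containing the principal $\slt$ are $\slt$, $\g$ and
\[ \mathfrak{sp}_{2m}\subset\mathfrak{sl}_{2m},\quad \mathfrak{so}_{2m+1}\subset\mathfrak{sl}_{2m+1},\quad \mathfrak{so}_{2m-1}\subset\mathfrak{so}_{2m},\quad \g_2\subset\mathfrak{so}_7,\mathfrak{so}_8,\mathfrak{sl}_7,\quad \mathfrak f_4\subset\mathfrak e_6. \]
For such an $\h$ the connected subgroup $H\subset G$ is adjoint. We identify $\mathrm{Out}(\h)$ with the group of automorphisms of $\h$ that fix $\slt$ pointwise.

Given $(\Delta,\h,\chi)$, choose $\Gamma'\subset\Gamma$ normal of finite index in $\Delta$. The finite group $\Delta/\Gamma'$ acts on $\M_H(\HH/\Gamma')$ by pullback combined with $\chi$. The action preserves the hyperk\"ahler structure and the Hitchin section, and it commutes with $\CC^\times$. Since $o$ has no automorphisms, the fixed points near $o$ form a hyperk\"ahler manifold and extend uniquely to representations $\Delta\to\mathrm{Aut}(\h)$ lifting $\chi$. In particular, they descend to $X$.

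\begin{defi}
Take the points of $\M_H(X)$ whose pullback is fixed by $\Delta/\Gamma'$. We let $Z(\Delta,\h,\chi)$ be the image in $\M_G$ of the irreducible component of this set through $o$.
\end{defi}

This is a conic hyperholomorphic subvariety. It has a branch at $o$ with tangent space $ds(W)\oplus J\,ds(W)$, where $W$ consists of the differentials on $\HH$ with values in $\h\cap\s$ that satisfy
\begin{equation}\label{eq:automorphic}
\delta^*w=\chi(\delta)w\qquad\text{for all }\delta\in\Delta.
\end{equation}

\section{The base of a hyperholomorphic subvariety}\label{sec:base}

From now on, $Z\subset\M_G$ is a conic hyperholomorphic subvariety of dimension $2d>0$ containing~$o$. We first show that its base is linear, then that the periods of its spectral curves are constrained, and finally that it contains many quadratic differentials.

\subsection{Linearity}

Let $h_a$ be the harmonic metric of $s(a)$, and let $\mathsf g_a$ be the hermitian metric induced on $\B$ by $s$. The next lemma says that the linear coordinates on $\B$ are normal coordinates for $\mathsf g$ in the sense of Bochner. It rests on \eqref{eq:commute}, which also underlies the conformal limit of~\cite{Opers}.

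\begin{lemm}\label{lemm:bochner}
We have $\mathsf g_a(\alpha,\beta)=\partial_\alpha\int_X\langle\Phi_a,\beta\rangle_{h_a}$. The Taylor series of $\mathsf g_a$ at $a=0$ is congruent to $\mathsf g_0$ modulo the ideal $(\bar a)$ generated by the antiholomorphic coordinates.
\end{lemm}

\begin{proof}
Put $\nu=h_a^{-1}\partial_\alpha h_a$. The derivative of Hitchin's equation says that $(-\bar\partial\nu,\alpha+[\nu,\Phi_a])$ is the harmonic representative of $(0,\alpha)$, cf.~\cite[Section~2]{Fr}. Therefore
\[ \mathsf g_a(\alpha,\beta)=\int_X\langle\alpha+[\nu,\Phi_a],\beta\rangle_{h_a}=\partial_\alpha\int_X\langle\Phi_a,\beta\rangle_{h_a}. \]
Write $h_a=h_0k$. Modulo $(\bar a)$, Hitchin's equation reads
\[ F_{h_0}+\bar\partial(k^{-1}\partial_{h_0}k)+[\Phi_0+a,k^{-1}\Phi_0^*k]=0. \]
By \eqref{eq:commute}, $k=1$ is a solution. The linearization at $a=0$, $k=1$ is invertible because $o$ is stable. So this is the only formal solution with constant term $1$, and $h_a\equiv h_0$ modulo $(\bar a)$.
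\end{proof}

\begin{prop}\label{prop:linear}
Let $Z_0$ be a branch of $Z$ at $o$. There is a graded subspace $W=\bigoplus W_j\subset\B$ of dimension $d$ with $s(W)\subset Z$ and the following properties, where $W^\perp$ is its $\mathsf g_0$-complement.
\begin{itemize}\itemsep=0pt
\item[$(i)$] For small $a\in W$, the tangent space of $Z_0$ at $s(a)$ is $ds(W)\oplus J\,ds(W)$, and the normal space is $ds(W^\perp)\oplus J\,ds(W^\perp)$.
\item[$(ii)$] For all $a\in W$ and $\beta\in W^\perp$ we have $\int_X\langle\Phi_a,\beta\rangle_{h_a}=0$.
\end{itemize}
\end{prop}

\begin{proof}
The branch $Z_0$ is smooth by Lemma~\ref{lemm:branch}, and it is invariant under the circle. Linearize the circle action at $o$ in coordinates adapted to $Z_0$. The weights are $j$ and $1-j$ with $j\geq2$, and $s(\B)$ is the subspace of positive weights. As $\Omega$ has weight one and is non-degenerate on $Z_0$, half of the weights of $Z_0$ are positive. So $B'=s^{-1}(Z_0)$ is smooth of dimension $d$. Put $W=T_0B'$.

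Along $s(B')$ we have $TZ_0=ds(TB')\oplus J\,ds(TB')$ by \eqref{eq:vertical}. Hence the $\mathsf g_a$-orthogonal projection $\Pi(a)\colon\B\to T_aB'$ is the restriction of the projection onto $TZ_0$, and it is holomorphic in $a\in B'$. Reduce the identity $\mathsf g_a(\Pi(a)\alpha,\beta)=\mathsf g_a(\alpha,\Pi(a)\beta)$ modulo the antiholomorphic coordinates of~$B'$. Lemma~\ref{lemm:bochner} gives
\[ \mathsf g_0(\Pi(a)\alpha,\beta)=\mathsf g_0(\alpha,\Pi(0)\beta). \]
Thus $\Pi(a)$ is constant, and $B'$ is open in $W$. This proves $s(W)\subset Z$ and (i).

By analyticity, $\mathsf g_a(W,W^\perp)=0$ for all $a\in W$. So the function in (ii) is antiholomorphic on~$W$. For $\beta\in W_j^\perp$ it has weight $j>0$ under the circle, so it vanishes.
\end{proof}

We write $\Pi\colon\B\to W$ for the projection with kernel $W^\perp$.

\subsection{Periods}

For $a\in\B$, let $\Sigma_a$ be the normalization of the reduced spectral curve of the adjoint representation. It may be disconnected. It carries the tautological form $\lambda$ and a locally constant multiplicity $m$. We write $\Tr$ for the sum over the sheets of $\Sigma_a\to X$. This sum and all $L^2$-norms on $\Sigma_a$ are weighted by $m$.

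Over a dense open subset of any irreducible subvariety of the base, the $\Sigma_a$ form a smooth family. There a tangent vector $\alpha$ defines the form $\omega_\alpha=\partial_\alpha\lambda$. It is holomorphic, being the contraction of the symplectic form of $T^*X$ with the deformation of $\Sigma_a$. Its class is the Gauss--Manin derivative of $[\lambda]$.

\begin{prop}\label{prop:periods}
We have $\Hit(Z)=W$. Over a dense Zariski open set $W^\circ\subset W$, the spaces
\[ V_a=\{\omega_\alpha+\overline{\omega_{\alpha'}}\mid\alpha,\alpha'\in W\}\subset H^1(\Sigma_a,\CC) \]
form a local system defined over $\mathbb Q$.
\end{prop}

\begin{proof}
\emph{Reduction to a smooth family.}
Let $Z'$ be the image of $Z$ in the moduli space of Higgs vector bundles under the adjoint representation. Let $B$ be the Hitchin image of $Z'$. Then $r:=\dim B=\dim\Hit(Z)\geq d$. Consider the direct sum maps from products of moduli spaces of degree zero. Choose one with the largest number of factors for which a component $T$ of the preimage of $Z'$ dominates $B$. Then $T$ is conic and hyperholomorphic, of dimension $2d'\leq2d$.

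By maximality, all summands are stable over a dense open conic subset $B^\circ\subset B$. By Lemma~\ref{lemm:branch}, the normalization $\tilde T$ of $T$ over $B^\circ$ is an immersed hyperk\"ahler manifold. Shrink $B^\circ$ so that it is smooth and $\tilde T\to B^\circ$ is a proper submersion. We also arrange that the curves $\Sigma_b$ form a smooth family, in which the points of $X$ where distinct eigenvalues meet do not collide. Let $\Sigma_b^\circ$ be the complement of the fibers over these points.

\emph{Estimates.}
We need weak forms of estimates of Simpson~\cite{Si92} and Mochizuki~\cite{Mo}. Let $b$ range over a compact subset of $B^\circ$, and let $(E,\Phi)\in\tilde T$ lie over $t\cdot b$ with $t\to\infty$. Let $\nabla$ be its Chern connection. For a fixed metric on $X$, the Bochner formula gives
\[ \triangle|\Phi|^2\geq c\bigl(|\nabla\Phi|^2+|[\Phi,\Phi^*]|^2\bigr)-C|\Phi|^2. \]
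The eigenvalues are $O(t)$, so $|\Phi|^2\leq C(|[\Phi,\Phi^*]|+t^2)$. The maximum principle gives $|\Phi|=O(t)$, and integration gives $\|\nabla\Phi\|+\|[\Phi,\Phi^*]\|=O(t)$. Thus $\Phi/t$ is bounded and tends in measure to the set of normal endomorphisms. In particular,
\begin{equation}\label{eq:energy}
\|\Phi\|=(1+o(1))\,t\|\lambda\|.
\end{equation}

On a compact subset of $\Sigma_b^\circ$, let $\pi$ be the projection onto the generalized eigenspace of $t\lambda$. It is a polynomial in $\Phi/t$ with coefficients independent of $t$. So $\pi$ is bounded and $\|\nabla\pi\|=O(1)$. The function $\frac12|\pi-\pi^*|^2=|\pi|^2-m$ tends to zero in measure. It is subharmonic, since $\pi$ is holomorphic and commutes with $\Phi$. Hence it tends to zero locally uniformly.

If $v=(\dot A,\dot\Phi)$ is tangent to $\tilde T$, the variation of the eigenvalue is $\omega_v=\tr(\pi\dot\Phi)/m$. The projections $\pi$ are asymptotically orthogonal, and a small neighborhood of the punctures carries a uniformly small part of the norm of a holomorphic form. Therefore
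\begin{equation}\label{eq:lower}
\|\omega_v\|\leq(1+o(1))\|v\|.
\end{equation}

\emph{Dimension of the base.}
Let $U\subset B^\circ$ be open and relatively compact. The volume form of $\tilde T$ is a multiple of $(\Omega\wedge\bar\Omega)^{d'}$, so the volume over $t\cdot U$ is proportional to $t^{2d'}$. The fibers are compact complex submanifolds, and their volume is constant. For the metric $\|\omega_\alpha\|$, the volume of $t\cdot U$ is proportional to $t^{2r}$. The coarea formula and \eqref{eq:lower} now give $r\leq d'$. Hence $r=d'=d$, and $\Hit(Z)=W$.

Let $\xi$ generate the $\CC^\times$-action, so that $\Omega=d\iota_\xi\Omega$. Holomorphic forms on a compact K\"ahler manifold are closed. The fibers of $\tilde T\to B^\circ$ are thus Lagrangian, and their components are complex tori.

\emph{Holonomy.}
Let $Q$ be such a torus over $b$. For a loop $\ell$ in $\Sigma_b^\circ$, the holonomy of the connection induced by $\pi\nabla\pi$ on $\det(\pi E)$ is a map $Q\to\CC^\times$. The homotopy classes of these maps define
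\[ \rho\colon H_1(Q,\ZZ)\to H^1(\Sigma_b^\circ,\ZZ), \]
which is locally constant in $b$. We may therefore compute $\rho$ on $t\cdot Q$ for large $t$.

Define a vector field $u$ along $t\cdot Q$ by $\langle v,u\rangle=\langle\omega_v,t\lambda\rangle$ for all $v$ tangent to $\tilde T$. By \eqref{eq:lower}, $\|u\|\leq(1+o(1))t\|\lambda\|$. Since $\xi$ is the harmonic part of $(0,\Phi)$, we have $\langle(0,\Phi),u\rangle=t^2\|\lambda\|^2$. Together with \eqref{eq:energy}, this gives $u=(0,\Phi)+o(t)$ in $L^2$. Hence
\[ Ju/t=(i\Phi^*/t,0)+o(1), \]
uniformly on $t\cdot Q$. Now $Ju$ is the Hamiltonian vector field of a covector on the base. That covector has weight two in $t$, and $\Omega$ has weight one. So $Ju/t$ corresponds to a translation-invariant real vector field $\zeta\in H_1(Q,\mathbb R)$ independent of $t$.

Up to sign, the logarithmic derivative of the holonomy along $(\dot A,\dot\Phi)$ is
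\[ \int_\ell\Bigl(\tr\pi(\dot A-\dot A^*)+O(|\dot\pi|\,|\nabla\pi|)\Bigr),\qquad |\dot\pi|=O(|\dot\Phi|/t). \]
Average this over $t\cdot Q$ and over an annulus of loops parallel to $\ell$. The errors are then controlled by $L^2$-norms, and they disappear as $t\to\infty$. We find that $\rho(\zeta)$ is a non-zero multiple of $m[\operatorname{Re}\lambda]$. Using $I\zeta$ gives $m[\operatorname{Im}\lambda]$ in the same way.

Hence $[\lambda]$ lies in a rational local system of rank at most $2d$. This local system contains the derivatives $[\omega_\alpha]$ and their conjugates, which span a space of dimension $2d$. Pulling back along the finite map $W\to B$ finishes the proof.
\end{proof}

In particular, $W$ does not depend on the branch $Z_0$. So $Z$ is smooth at $o$.

\subsection{Quadratic differentials in the base}

Let $a\in W$ be arbitrary. Choose a holomorphic disc $a(\tau)$ in $W$ with $a(0)=a$ and $a(\tau)\in W^\circ$ for $\tau\neq0$. After base change, the maps $\Sigma_{a(\tau)}\to T^*X$ have a nodal limit $\Sigma_{\lim}\to T^*X$. By a \emph{small loop} we mean a component of the preimage of a sufficiently small circle around a point of $X$. For small $\tau$, it gives a loop in $\Sigma_{a(\tau)}$ that is trivial or a vanishing cycle.

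\begin{lemm}\label{lemm:limit}
For each $v\in V$ there is a form $\eta$ on the normalization of $\Sigma_{\lim}$, with at most simple poles, that has the same periods as $v$ on small loops and satisfies $\Tr(\lambda\eta)\in W_2$.
\end{lemm}

\begin{proof}
By Proposition~\ref{prop:periods}, $V$ is a direct summand of the variation of Hodge structure $H^1$. In the limit mixed Hodge structure, $F^1$ is the space of sections of the dualizing sheaf of $\Sigma_{\lim}$. It surjects onto the weight two quotient, which is dual to the span of the vanishing cycles. The same holds for the summand $V$. So we can take $\eta=\lim\omega_{\alpha(\tau)}$ with $\alpha(\tau)\in W$. Finally, $\Tr(\lambda^2)$ is a fixed multiple of $a_2$, so $\Tr(\lambda\omega_\alpha)$ is a multiple of $\alpha_2\in W_2$.
\end{proof}

\begin{prop}\label{prop:many}
If $\dim Z>6\dim G+8\rk G$, then $\dim W_2\geq6$.
\end{prop}

\begin{proof}
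We have $d>3\dim G+4\rk G=\sum_j(6j+1)\dim\s_j$. So $\dim W_k>(6k+1)\dim\s_k$ for some~$k$. Fix any $x'\in X$. We will find a non-zero element of $W_2$ vanishing to order at least five at $x'$. For general $x'$, this implies the claim.

Let $W'\subset W_k$ consist of the elements vanishing to order at least $5k+1$ at $x'$. Then $\dim W'>k\dim\s_k$. At a general point $x$ with coordinate $z$, let $L_i\subset\s_k$ be the space of coefficients of $z^i$ of those elements of $W'$ that vanish to order at least $i$. Differentiating such elements with respect to the point $x$ shows that $L_i\subset L_{i-1}$. Hence there is $0\neq e\in L_k\subset L_{k-2}$. Choose
\[ a=z^k(e+O(z))\in W',\qquad \alpha=z^{k-2}(e+O(z))\in W'. \]

Let $c_i$ be the distinct eigenvalues of $\ad(e_-+e)$, with multiplicities $m_i$. They are not all zero. Near $x$, the eigenvalues of $\ad\Phi_a$ form clusters $(c_i+o(1))z\,dz$. Let $\ell_i$ be the sum, with multiplicities, of the small loops around $x$ in the $i$-th cluster.

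For a differential $w\in W_k$ close to $a$, the sum of the eigenvalues in that cluster is $z\Lambda_i(w/z^k)\,dz$ along the circle. Here $\Lambda_i$ is holomorphic near $e$ and homogeneous of degree $1/k$, with $\Lambda_i(e)=m_ic_i$. Euler's identity gives
\[ \lim_{\tau\to0}\int_{\ell_i}\omega_\alpha=\frac{2\pi\sqrt{-1}}{k}\,m_ic_i. \]
The period vectors of $V$ on the $\ell_i$ form a rational subspace independent of $\tau$. It contains $(m_ic_i)_i$, and therefore also $(m_i\bar c_i)_i$.

Lemma~\ref{lemm:limit} now gives a form $\eta$ with total residue $m_i\bar c_i$ along $\ell_i$ and $q=\Tr(\lambda\eta)\in W_2$. We have $q(x)=\sum m_i|c_i|^2\neq0$. In a coordinate $z$ at $x'$, we have $\lambda=O(|z|^{5+1/k})\,dz$ and $\eta=O(|z|^{-1})\,dz$. So $q$ vanishes to order at least five at $x'$.
\end{proof}

\section{Uniform covers}\label{sec:uniform}

In this section we recover the orbifold from $W_2$. Following~\cite{HS}, we call a branched cover \emph{uniform} if all points in each fiber have the same ramification index. A uniform cover with source $X$ has the form $\HH/\Gamma\to\HH/\Delta$.

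\begin{theo}\label{theo:uniform}
If $\dim W_2\geq3$, then $W_2$ is the space of $\Delta$-invariant quadratic differentials for a Fuchsian group $\Delta\supset\Gamma$. The index $n=[\Delta:\Gamma]$ satisfies $n(\dim W_2-1)\leq4g-4$.
\end{theo}

\begin{proof}
Near $o$, the intersection of $Z$ with $\M_{\PGL(2,\CC)}$ is an intersection of totally geodesic submanifolds. It is smooth with tangent space $ds(W_2)\oplus J\,ds(W_2)$. We may therefore assume that $G=\PGL(2,\CC)$ and $W=W_2$.

Let $Y$ be the normalization of the image of $X$ under the linear system $W$. Let $p\colon X\to Y$ be the induced map and $n$ its degree. Then $n(\dim W-1)\leq4g-4$, so $n\leq2g-2$. Let $D\subset Y$ be the set of branch values. We write $p_*$ for the trace of quadratic differentials. It takes values in $H^0(Y,K_Y^2(D))$.

\emph{The differentials descend.}
Near a general point $y\in Y$, write $q\in W$ as $q_i(y)\,dy^2$ on the sheets $i=1,\dots,n$. The ratios $c_i=q_i/q_1$ do not depend on $q$. As $\dim W\geq3$, some $q\in W$ has zeros of order exactly two along $p^{-1}(y)$.

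Apply Lemma~\ref{lemm:limit} at $q$. On the sheets $\pm\sqrt q$, the forms $\eta$ constructed there are $\pm\alpha/\sqrt q$ with $\alpha\in W$. So the periods of $V$ on the small loops over $p^{-1}(y)$ span the line generated by $(\pm\sqrt{c_i(y)})_i$. This line is rational. Hence $\sqrt{c_i(y)}\in\mathbb Q$ for general $y$, and the $c_i$ are positive constants.

The function equal to $q_i^n/(q_1\cdots q_n)$ on the $i$-th sheet is then locally constant on the complement of a finite subset of $X$. So it is constant, and all $c_i$ equal $1$. Thus each $q\in W$ is $p^*\varphi$ with $\varphi=p_*q/n$.

\emph{Two identities.}
Let $0\neq q\in W$ and $t>0$. The harmonic metric of $s(tq)$ corresponds to a smooth conformal metric $t|q|e^{v_t}$ on $X$. With the Laplacian of the flat metric $t|q|$, Hitchin's equation is
\begin{equation}\label{eq:sinh}
\triangle v_t=16\sinh v_t.
\end{equation}
We have $v_t>0$. On compact sets without zeros of $q$, both $v_t$ and its gradient are $O(e^{-c\sqrt t})$, see \cite{DN,Mi}. For $\beta\in W^\perp$, Proposition~\ref{prop:linear}(ii) says that $\int_X(\beta/q)|q|e^{-v_t}=0$. Letting $t\to\infty$ and then subtracting, we get
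\begin{equation}\label{eq:two}
\int_X\frac\beta q\,|q|=0,\qquad \int_X\frac\beta q\,(1-e^{-v_t})\,t|q|=0.
\end{equation}

\emph{The complement is the kernel of the trace.}
Here we follow \cite[Section~2.3]{Jia}. Fix $0\neq p^*\varphi_0\in W$, and consider the finite complex measure $\mu=(p_*\beta/\varphi_0)|\varphi_0|$ on $Y$. Apply the first identity to $q=p^*(w\varphi_0-\varphi)$ with $w\in\CC$. It says that the pushforward of $\mu$ by $\varphi/\varphi_0$ has zero convolution with $\bar z/|z|$. The Fourier transform of this kernel is smooth and non-zero away from the origin, so the pushforward vanishes.

This holds for all $p^*\varphi\in W$. A finite measure on a vector space is determined by its linear projections, and $W$ embeds $Y$ birationally. Hence $\mu=0$, that is, $p_*\beta=0$. It follows that $W^\perp=\ker p_*$ and $\Pi=p^*p_*/n$.

Let $y\in D$, and let $n_x$ be the ramification index at $x\in p^{-1}(y)$. Fix a coordinate at $y$, and write $\res_y$ for the coefficient of the simple pole of a quadratic differential. Let $b_x(\beta)$ be the contribution of the sheets through $x$ to $\res_yp_*\beta$. If $n_x=1$, then $b_x=0$. Otherwise $b_x$ is a non-zero multiple of the coefficient of $z^{n_x-2}$ in $\beta$, in a coordinate in which $p$ is $z^{n_x}$. Since $\sum_x(n_x-1)<2g-2$, Riemann--Roch shows that the $b_x$ with $n_x\geq2$ can be prescribed arbitrarily.

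In particular, some $p_*\beta$ has a pole at $y$. Its pullback lies in $W$ and is holomorphic, so $n_x\geq2$ on the whole fiber. Hence all of $H^0(Y,K_Y^2(D))$ pulls back holomorphically, and
\[ W=p^*H^0(Y,K_Y^2(D)). \]
Replacing $\beta$ by $\beta-\Pi\beta$, we also see that any values $b_x$ on $p^{-1}(y)$ with sum zero occur for some $\beta\in W^\perp$.

\emph{Uniformity.}
We compute the limit of the second identity in \eqref{eq:two}. Only small discs around the zeros of $q$ contribute. At a zero $x$ write $q=z^{k-2}dz^2$, and let $[\beta/q]_x$ be the constant Laurent coefficient of $\beta/q$. By the maximum principle, $v_t$ differs on the disc from each of its rotations by at most its boundary values, which are exponentially small. So the disc contributes $[\beta/q]_x\int(1-e^{-v_t})t|q|+o(1)$.

The flat metric has cone angle $k\pi$ at $x$. In terms of the distance $\varrho$ from $x$, the leading term of $v_t$ is $-\gamma\log\varrho$ with $\gamma=2-4/k$. Integrate \eqref{eq:sinh} over the disc, first as it stands and then after multiplying by $\varrho\,\partial_\varrho v_t$. This gives
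\[ 16\int\sinh v_t=k\pi\gamma+o(1),\qquad 16\int(\cosh v_t-1)=\frac{k\pi\gamma^2}{4}+o(1). \]
The difference is $16\int(1-e^{-v_t})=k\pi(1-4/k^2)+o(1)$. Writing $k_x=2+\operatorname{ord}_xq$, we conclude that
\[ \sum_x k_x\Bigl(1-\frac4{k_x^2}\Bigr)[\beta/q]_x=0\qquad\text{for all }\beta\in W^\perp. \]

Take $q=p^*\varphi$, where $\varphi$ has a pole at every point of $D$. The terms over a zero of $\varphi$ cancel, because $p_*\beta=0$. Over $y\in D$ we have $k_x=n_x$ and $n_x[\beta/q]_x=b_x(\beta)/\res_y\varphi$. Thus
\[ \sum_{y\in D}\frac1{\res_y\varphi}\sum_{x\in p^{-1}(y)}\Bigl(1-\frac4{n_x^2}\Bigr)b_x(\beta)=0. \]
Since $h^0(K_Y^2(D))\geq3$, Riemann--Roch shows that the functionals $\res_y$ are non-zero and pairwise non-proportional. Their reciprocals are then linearly independent functions of $\varphi$. So each inner sum vanishes whenever $\sum_xb_x=0$. This forces $n_x$ to be constant on $p^{-1}(y)$.
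\end{proof}

\section{The classification}\label{sec:class}

In this section we assume $\dim W_2\geq6$. Let $\Delta$ and $p\colon X\to Y=\HH/\Delta$ be as in Theorem~\ref{theo:uniform}. For general $y\in Y$, put $F=F_y=p^{-1}(y)$. We have $2n<2g-2$, and hence
\begin{equation}\label{eq:vanish}
H^1(X,K^j(-iF))=0\qquad\text{for }j\geq2,\ i\leq j.
\end{equation}

\subsection{The Hitchin map along the rank two locus}

Consider the Zariski dense representations $\Gamma\to\PGL(2,\CC)$ that extend to $\Delta$, and let $S$ be the connected component of this set containing $o$. As in Section~\ref{sec:examples}, it is a hyperk\"ahler manifold. Its tangent space at $o$ is $ds(W_2)\oplus J\,ds(W_2)$, and it maps to the smooth locus of $\M_G$. Its germ at $o$ maps into $Z$, and so all of $S$ does. As $Z$ is smooth at $o$, the map lifts to the normalization of~$Z$. By Lemma~\ref{lemm:branch}, this selects a branch of $Z$ at each $z\in S$, and we get a holomorphic splitting
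\[ T\M_G|_S=TZ\oplus N. \]

\begin{lemm}\label{lemm:families}
\begin{itemize}\itemsep=0pt
\item[$(i)$] A non-empty open subset of $S$ is covered by images of compact complex tori. Each image passes through a point $s(q)$ with $q\in W_2$ small, lies in $\Hit^{-1}(q)$, and consists of Higgs fields without zeros.
\item[$(ii)$] For general $y$, there is a point of $S$ whose Higgs field has zero divisor $F_y$.
\end{itemize}
\end{lemm}

\begin{proof}
We use the spectral correspondence~\cite{BNR}, as in the Hecke modified pullback of~\cite{HS}. Let $q=p^*\varphi\in W_2$, where $\varphi$ has a simple zero outside $D$. The inclusion $K\subset p^*K_Y(D)$ maps the curve $\{\lambda^2=q\}$ onto the integral curve $C=\{\lambda^2=\varphi\}$ in the total space of $K_Y(D)$.

Take a torsion-free sheaf on $C$ of rank one and degree zero that is locally free over $D$. Its pullback is the spectral sheaf of a $\Delta$-invariant $\PGL(2,\CC)$-Higgs bundle on $X$, and $\mathcal O_C$ gives $s(q)$. The monodromy is Zariski dense, since for a proper reductive subgroup $q$ would locally be a square. So line bundles of degree zero and their limits among such sheaves give points of $S$.

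For general $\varphi$, the curve $C$ is smooth. Its Prym variety has dimension $\dim W_2$ and maps finitely to $S$. This gives~(i).

Since $\dim W_2\geq6$, the system $|K_Y^2(D-2y)|$ has a moving part. So we can choose $\varphi$ with an exact double zero at $y$ and a simple zero outside $D$. Then $C$ has a node over $y$. A sheaf that fails to be locally free exactly at this node is a limit of line bundles, and it gives~(ii).
\end{proof}

Let $z=(P,\Phi)\in S$ be as in (ii). Then $\Phi$ defines a section $\Psi$ of $\ad P\otimes K(-F)$ that is everywhere regular in $\g$. The tangent space is $T_z\M_G=\mathbb H^1(\ad P\to\ad P\otimes K)$. It surjects onto $H^0(\coker\ad\Phi)$, and $d\kappa(\Psi)$ identifies this cokernel modulo torsion with $\bigoplus_jK^j(-(j-1)F)\otimes\s_j$. Since $\kappa_j$ has degree $j$, we obtain
\begin{equation}\label{eq:image}
\operatorname{im}d\Hit_z=\bigoplus_jH^0\bigl(K^j(-(j-1)F)\bigr)\otimes\s_j.
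\end{equation}
The same argument with $F=0$ shows that $d\Hit$ is surjective along the tori in (i).

\begin{lemm}\label{lemm:intertwine}
Everywhere on $S$ we have $d\Hit(TZ)\subset W$ and $d\Hit(N)\subset W^\perp$.
\end{lemm}

\begin{proof}
The first inclusion follows from $\Hit(Z)=W$. For $\mu\in\B^*$, let $\xi_\mu$ be the Hamiltonian vector field of $\mu\circ\Hit$. The second inclusion says that $\xi_\mu\in TZ$ whenever $\mu$ annihilates $W^\perp$. For small $q$, this holds at $s(q)$ by Proposition~\ref{prop:linear}(i) and \eqref{eq:vertical}.

Let $\nu$ be the normal component of $\xi_\mu$ along a torus from Lemma~\ref{lemm:families}(i). The holomorphic function $d\Hit(\nu)$ is constant and vanishes at $s(q)$. So $\nu$ is a section of $\ker d\Hit$. This bundle is trivialized by Hamiltonian vector fields, so $\nu$ is constant, and thus zero. Hence the claim holds on an open subset of $S$, and therefore on all of $S$.
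\end{proof}

A coordinate at $y$ trivializes $K$ along $F$. It defines an evaluation map $\ev_y\colon\B\to\s^F$, which is surjective by \eqref{eq:vanish}.

\begin{lemm}\label{lemm:local}
For general $y$ we have $\s^F=\ev_y(W)\oplus\ev_y(W^\perp)$.
\end{lemm}

\begin{proof}
Let $\B_j(i,y)\subset\B_j$ consist of the sections vanishing to order at least $i$ along $F_y$. By \eqref{eq:image} and Lemma~\ref{lemm:intertwine}, $\Pi$ preserves $\B_j(j-1,y)$ for general $y$. For $1\leq i\leq j-1$, the leading coefficients of elements of $\B_j(i,y)$ along $F_y$ are arbitrary, by \eqref{eq:vanish}. So the local sections of $y\mapsto\B_j(i,y)$ and their derivatives span $\B_j(i-1,y)$. By descending induction, $\Pi$ preserves $\B_j(1,y)$. It thus preserves $\ker\ev_y$, which is the claim.
\end{proof}

\subsection{The subalgebra}

Embed $\slt$ diagonally in $\g^F$, where it is again principal. Let $\h_y$ and $\h'_y$ be the $\slt$-submodules generated by $\ev_y(W)$ and $\ev_y(W^\perp)$. By Lemma~\ref{lemm:local}, $\g^F=\h_y\oplus\h'_y$.

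\begin{prop}\label{prop:algebra}
For general $y$, the space $\h_y$ is a simple subalgebra of $\g^F$ containing $\slt$. It is locally constant in $y$.
\end{prop}

\begin{proof}
Let $z=(P,\Phi)$ be as in Lemma~\ref{lemm:families}(ii). Bundles in $S$ descend to a neighborhood of $y$, so we may identify $(\ad P\otimes K)|_F$ with $\g^F$. Since $\Phi|_F=0$, the variation of the Higgs field along $F$ is a well-defined map
\[ \epsilon\colon T_z\M_G\to\g^F. \]
Its cokernel embeds in $\mathbb H^2(\ad P\to\ad P\otimes K(-F))=\bigoplus_jH^1(K^j(-jF))\otimes\s_j$, which vanishes by \eqref{eq:vanish}. So $\epsilon$ is surjective. Applying this to $\PGL(2,\CC)$ and averaging over the cover shows that $\epsilon(T_zS)$ is the diagonal $\slt$.

\emph{We have $\epsilon(T_zZ)=\h_y$.}
Let $v\in T_zZ$ and $x\in\slt$. Choose a curve $z(\tau)$ in $S$ whose Higgs fields restrict to $\tau x+O(\tau^2)$ on $F$. Extend $v$ to a section $v(\tau)$ of $TZ$. The $j$-th component of $\ev_yd\Hit(v(\tau))$ is
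\[ \tau^{j-1}d\kappa_j(x)(\epsilon v)+O(\tau^j). \]
So Lemma~\ref{lemm:intertwine} gives $d\kappa(x)(\epsilon v)\in\ev_y(W)$. Now $d\kappa(e_-)$ is the projection onto the highest weight vectors $\s^F$. Letting $x$ run through the conjugates of $e_-$ in $\slt$, we see that the submodule generated by $\epsilon v$ has its highest weight vectors in $\ev_y(W)$. Hence $\epsilon(T_zZ)\subset\h_y$. In the same way $\epsilon(N_z)\subset\h'_y$. Both inclusions are equalities, as $\epsilon$ is surjective.

\emph{The space $\h_y$ is a subalgebra.}
Along a curve in $Z$ with tangent vector $v\in T_zZ$, the $j$-th component of $\ev_y\circ\Hit$ is $\tau^j\kappa_j(\epsilon v)+O(\tau^{j+1})$. Since $\Hit(Z)=W$, it follows that
\[ \kappa(\h_y)\subset\ev_y(W). \]
Let $l$ be a linear form on $\s^F$ annihilating $\ev_y(W)$. The invariant polynomial $f=l\circ\kappa$ vanishes on $\h_y$. So its gradient $\operatorname{grad}f$ maps $\h_y$ into the Killing complement $\h_y^\perp$.

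Differentiate $[\operatorname{grad}f(x),x]=0$ at $x=e_-$ in a direction $w\in\h_y$. This gives
\[ [\operatorname{grad}f(e_-),w]\in[e_-,\h_y^\perp]\subset\h_y^\perp. \]
The vector $\operatorname{grad}f(e_-)$ commutes with $e_-$ and pairs with $\s^F$ as $l$. So these vectors are exactly the lowest weight vectors of $\h_y^\perp$, and they generate it as an $\slt$-module. Hence $[\h_y^\perp,\h_y]\subset\h_y^\perp$. By invariance of the Killing form, $[\h_y,\h_y]\subset\h_y$.

\emph{It is simple and rigid.}
By Theorem~\ref{theo:uniform}, $\ev_y(W_2)$ is the diagonal line $\CC e_+$. So $\h_y$ contains $\slt$ and no other copy of its adjoint module. The principal $\slt$ has zero centralizer, so it lies in no proper parabolic subalgebra. A subalgebra that lies in no proper parabolic subalgebra is semisimple \cite[Chapter~VIII, \S10]{Bo}. Thus $\h_y$ is semisimple. The projection of $\slt$ to each simple factor is non-zero and gives a copy of the adjoint module. So there is only one factor.

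By Whitehead's lemma, the derivative of $y\mapsto\h_y$ is given by $\ad w$ for some $w\in\g^F/\h_y$. All $\h_y$ contain $\slt$, so $w$ is $\slt$-invariant. There are no non-zero invariants, and hence $w=0$.
\end{proof}

\begin{theo}\label{theo:class}
Let $Z\subset\M_G$ be a conic hyperholomorphic subvariety containing $o$, with base~$W$. Suppose that $\dim W_2\geq6$, which holds if $\dim Z>6\dim G+8\rk G$. Then $Z=Z(\Delta,\h,\chi)$ for some triple $(\Delta,\h,\chi)$.
\end{theo}

\begin{proof}
The dimension criterion is Proposition~\ref{prop:many}. Lift $w\in\B$ to $\HH$ and form
\[ \hat w=(\delta^*w)_{\delta\in\Gamma\backslash\Delta}. \]
At a point over $y$, the value of $\hat w$ is $\ev_y(w)$, up to rescaling its graded components. The preimage in $\HH$ of a cofinite subset of $Y$ is connected. So Proposition~\ref{prop:algebra} gives a single simple subalgebra $\hat\h\subset\g^{\Gamma\backslash\Delta}$ containing the diagonal $\slt$. By Lemma~\ref{lemm:local},
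\[ W=\{w\in\B\mid\hat w\text{ takes values in }\hat\h\}. \]

The group $\Delta$ permutes the factors, preserves $\hat\h$ and fixes $\slt$ pointwise. Since $\hat\h$ is simple, the projection to the factor of the trivial coset identifies it with a subalgebra $\h\subset\g$ containing $\slt$. We obtain a homomorphism $\chi\colon\Delta\to\mathrm{Out}(\h)$, trivial on $\Gamma$, such that $\hat\h=\{(\chi(\delta)x)_\delta\mid x\in\h\}$. Thus $W$ is the space defined by \eqref{eq:automorphic}.

So $Z$ and $Z(\Delta,\h,\chi)$ have branches at $o$ with the same tangent space. These branches are totally geodesic, so they coincide. Both subvarieties are irreducible, and hence they are equal.
\end{proof}

\end{document}
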